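\documentclass[reqno]{amsart}

\usepackage{amssymb,amsthm,mathtools,hyperref}

\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}

\begin{document}

\title{Special values of $L$-functions in almost linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Riemann zeta function $\zeta(s)$, the Dirichlet $L$-functions $L(s,\chi)$ and their derivatives can be computed to $p$-bit accuracy in $p^{1+o(1)}$ bit operations at every fixed rational point $s$. The best published bound was $p^{3/2+o(1)}$; the exponent~$1$ was asserted for $\zeta(s)$ by Borwein and Borwein in 1988, without an algorithm. We obtain the same complexity for the gamma function at arbitrary complex points, for the Stieltjes constants and Khinchin's constant, and for Dedekind, Artin and modular $L$-functions at rational points. Each number is reduced to generating functions of the integer points in semialgebraic sets. These are evaluated modulo small primes with the tensor network algorithm from the recent refutation of the Exponential Time Hypothesis.
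\end{abstract}

\maketitle

\section{Introduction}

Given a Dirichlet character $\chi$ of modulus $q$, the function $L(s,\chi)=\sum_{n\ge1}\chi(n)n^{-s}$ can be assembled from the Hurwitz zeta function $\zeta(s,a)=\sum_{n\ge0}(n+a)^{-s}$ as
\begin{equation}
L(s,\chi)=\sum_{r=1}^{q}\chi(r)\left(r^{-s}+q^{-s}\zeta(s,1+r/q)\right).
\label{eq:dirichlet}
\end{equation}
Taking $q=1$ gives $\zeta(s)$. For $\Real(a)>1/2$, the continuation of $\zeta(s,a)$ to all $s\ne1$ is provided by the integral~\cite{JB19}
\begin{equation}
(s-1)\,\zeta(s,a)=\frac{\pi}{2}\int_{-\infty}^{\infty}\frac{(a-\tfrac12+ix)^{1-s}}{\cosh^2(\pi x)}\,dx .
\label{eq:integral}
\end{equation}

Euler--Maclaurin summation gives $p$ bits of these functions in $p^{2+o(1)}$ bit operations. Johansson~\cite{Joh21a} lowered the cost for $L(s,\chi)$ to $p^{3/2+o(1)}$ at algebraic $s$, by evaluating each of the $p^{1/2+o(1)}$ terms of the approximate functional equation in quasilinear time. He asked whether a $p^{1+o(1)}$ algorithm exists when $s$ is not an integer. We give one for every rational $s$.

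All algorithms below are deterministic and run on a multitape Turing machine. We say that a number is computable in \emph{almost linear time} if it can be approximated with absolute error less than $2^{-p}$ in time
\[
p\,\exp\!\left(O\!\left(\frac{\log p}{\sqrt{\log\log p}}\right)\right)=p^{1+o(1)}
\]
and space $p(\log p)^{O(1)}$. Complex inputs are supplied to $O(p)$ bits.

\begin{theorem}
\label{thm:main}
Fix $s\in\QQ$ and $j\in\ZZ$. The coefficient of $(u-s)^j$ in the Laurent expansion at $s$ of each of the following functions is computable in almost linear time:
\begin{enumerate}
\item[(a)] $L(u,\chi)$, for any fixed Dirichlet character $\chi$;
\item[(b)] $\zeta(u,a)$, uniformly for $a\in\CC$ with $\Real(a)\ge1$ and $|a|\le p^{O(1)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) follows from (b) and \eqref{eq:dirichlet}. For (b), it suffices to compute a fixed number of $s$-derivatives of \eqref{eq:integral}. The trapezoidal rule turns each of them into a sum of $O(p^2)$ terms. We show in \S\ref{sect:overall} that this sum agrees, to the required accuracy, with a linear combination of a bounded number of generating functions
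\begin{equation}
\sum_{y\in A}z_1^{y_1}\cdots z_k^{y_k},\qquad |z_i|\le1 .
\label{eq:gf}
\end{equation}
Here $k$ is bounded, and $A\subset\ZZ_{\ge0}^k$ is cut out of a box of side $p^{O(1)}$ by a bounded number of polynomial inequalities. Theorem~\ref{thm:gf} evaluates \eqref{eq:gf} in almost linear time.
\end{proof}

The two steps are carried out in full in \S\ref{sect:algorithm}. The first goes against the usual aim of shortening a series. For example, if $X$ and $T$ are suitable powers of $p$, then the formulas of \S\ref{sect:powers} and \S\ref{sect:smoothing} give
\[
(1-\sqrt2)\,\zeta(\tfrac12)=\frac2T\sum_{n,k\ge1}\,\sum_{l\in\ZZ}(-1)^{n+k}\exp\!\left(-\frac{nk^2}{X}-\frac{\pi nl^2}{T^2}\right)+O(2^{-p}).
\]
This series has far more significant terms than the approximate functional equation. Its merit is that every term is a monomial in just two high-precision constants, with exponents obtained from $O(\log p)$ bits by a few multiplications. Modulo a small prime, summing it is therefore a counting problem of size $O(\log p)$. The tensor network algorithm with which OpenAI~\cite{Ope26} refuted the Exponential Time Hypothesis solves such a problem in time $2^{o(\log p)}=p^{o(1)}$, and $p^{1+o(1)}$ primes are enough. That algorithm is stated as Theorem~\ref{thm:network} below. It comes from a recent preprint, and all our complexity bounds depend on it.

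Borwein and Borwein~\cite{BB88} listed a quasilinear bound for $\zeta(s)$ at rational points in 1988, but described no algorithm. Johansson~\cite{Joh21a} argued that their analysis was mistaken. His recent paper~\cite{Joh26} extends the $p^{3/2+o(1)}$ bound to a large class of sums, and reports that every method known to him still misses their bound by a factor $p^{1/2}$. Theorem~\ref{thm:main} shows that the exponent they stated is correct, although our $p^{o(1)}$ factor is larger than their power of $\log p$.

Subexponential counting has already been applied to exact problems about primes, by Ni and by Ye; see \cite{Ye26} and the account of Ni's work given there. Those papers contain linear-size networks for integer arithmetic, the expansion of analytic weights into products over bits, and the use of Chinese remaindering with blocks of bits to keep the coefficient ring small. We use all three ideas. There the number of digits is polynomial in the size of the network, whereas here it is exponential. To separate the precision from the size of the network, we treat repeated squares as independent variables and reduce twice modulo primes. This device is due to Kedlaya and Umans~\cite{KU11}; see also \cite{GHHKS23} for a numerical use of their method.

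In \S\ref{sect:applications} we give consequences and extensions of Theorem~\ref{thm:main}. The algorithm is described in \S\ref{sect:algorithm}, and \S\ref{sect:series} adapts it to more general Dirichlet series. The case of irrational $s$, which we do not settle, is discussed in \S\ref{sect:irrational}.

\section{Applications and generalizations}
\label{sect:applications}

\subsection{Stieltjes constants}

The generalized Stieltjes constants are defined by
\[
\zeta(u,a)=\frac1{u-1}+\sum_{n\ge0}\frac{(-1)^n}{n!}\gamma_n(a)(u-1)^n .
\]
By Theorem~\ref{thm:main}, each of them is computable in almost linear time. Among the classical constants $\gamma_n=\gamma_n(1)$, such a bound was known only for Euler's constant $\gamma_0$; for the others, \cite{Joh21a} gives $p^{3/2+o(1)}$. The same improvement applies to the Glaisher--Kinkelin constant $\exp(1/12-\zeta'(-1))$.

\subsection{The gamma function}

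At algebraic points, $\Gamma(z)$ can be computed in quasilinear time by binary splitting. At a general complex point, the best published bound has been $p^{3/2+o(1)}$ since the work of P.~Borwein~\cite{Bor87}; see the survey~\cite{Joh21b}. Since Theorem~\ref{thm:main} makes no arithmetic assumption on $a$, we can close this gap.

\begin{theorem}
\label{thm:gamma}
The value $\log\Gamma(z)$ is computable in almost linear time, uniformly for $z\in\CC$ with $\Real(z)\ge1$ and $|z|\le p^{O(1)}$. So is $\Gamma(z)$, uniformly on any compact subset of $\CC$ that contains no pole.
\end{theorem}

\begin{proof}
Lerch's formula reads $\log\Gamma(z)=\zeta'(0,z)+\frac12\log(2\pi)$, where the prime denotes differentiation in the first argument. This gives the first assertion. The second follows by exponentiating and applying $\Gamma(z+1)=z\Gamma(z)$ a bounded number of times.
\end{proof}

The polygamma functions and the Barnes $G$-function are covered in the same way, through the identities $\psi(z)=-\gamma_0(z)$, $\psi^{(n)}(z)=(-1)^{n+1}n!\,\zeta(n+1,z)$ for $n\ge1$, and $\log G(z+1)=z\log\Gamma(z)+\zeta'(-1)-\zeta'(-1,z)$.

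\subsection{$L$-functions of higher degree}

For an $L$-function of degree $d$, the approximate functional equation has about $p^{d/2}$ terms. It therefore gives no subquadratic algorithm once $d\ge2$ \cite[\S1.6]{Joh26}. Our exponent does not depend on the degree.

\begin{theorem}
\label{thm:higher}
Fix one of the following functions:
\begin{enumerate}
\item[(a)] the Epstein zeta function of a positive definite integral quadratic form;
\item[(b)] the Hecke $L$-function of a character of finite order of a number field, for instance a Dedekind zeta function;
\item[(c)] the $L$-function of a holomorphic newform of weight at least $2$;
\item[(d)] an Artin $L$-function.
\end{enumerate}
Then each of its Laurent coefficients at each rational point is computable in almost linear time.
\end{theorem}

The proof is in \S\ref{sect:higher}. The theorem includes the derivatives $L^{(r)}(E,1)$ for elliptic curves $E/\QQ$, the leading terms in Stark's conjectures, and the Madelung constant of sodium chloride.

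\subsection{Slowly converging sums}

Neither a functional equation nor an Euler product is essential.

\begin{theorem}
\label{thm:sums}
Let $F(n)$ be a fixed polynomial, with algebraic coefficients, in finitely many functions $(n+\alpha)^r$ and $\log(n+\alpha)$, where the numbers $\alpha$ are algebraic and the exponents $r$ are rational. If $\sum_{n\ge n_0}F(n)$ converges absolutely, then its value is computable in almost linear time.
\end{theorem}

The proof is in \S\ref{sect:sums}. Two examples are the constant of Theodorus $\sum_{n\ge1}n^{-1/2}(n+1)^{-1}$ and Khinchin's constant $K_0$, which satisfies
\[
\log 2\,\log K_0=-\sum_{n\ge2}\log\!\left(1-\frac1n\right)\log\!\left(1+\frac1n\right).
\]
The first subquadratic bound for these two numbers was $p^{3/2+o(1)}$, obtained in~\cite{Joh26}.

\section{The algorithm}
\label{sect:algorithm}

We assume that $p$ is large and put $m=\lceil\log_2p\rceil$. The word \emph{bounded} and all implied constants refer to bounds independent of $p$ and of the input $a$.

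An error is \emph{negligible} if it is at most $p^{O(1)}2^{-p}$. It suffices to compute with negligible error, since we may double $p$ at the outset.

A complex number, possibly depending on $p$ and $a$, is \emph{cheap} if it has modulus $p^{O(1)}$ and can be approximated with negligible error in time $p(\log p)^{O(1)}$. The input $a$, fixed algebraic numbers, $\pi$, and $\Gamma(r)^{\pm1}$ for fixed rational $r>0$ are cheap. So are sums and products of two cheap numbers, and $e^{\xi}$ for cheap $\xi$ with $\Real(\xi)\le0$. See \cite{Bre76,Joh21b} for these classical facts.

A \emph{small polynomial} is an integer polynomial with a bounded number of variables, bounded degree, and coefficients of size $p^{O(1)}$ that can be computed in time $m^{O(1)}$. A \emph{region} is the set of points of $\ZZ^k\cap[-H,H]^k$, with $k$ bounded and $H=p^{O(1)}$, that satisfy a fixed Boolean combination of inequalities $P\ge0$ with $P$ a small polynomial. In particular, a region has $p^{O(1)}$ points.

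\subsection{Tensor networks}

A \emph{Boolean tensor network} over a commutative ring $R$ is a finite multigraph with edge set $E$, together with a function $T_v:\{0,1\}^{E(v)}\to R$ for each vertex $v$. Here $E(v)$ is the set of edges at $v$. The \emph{value} of the network is
\[
\sum_{x\in\{0,1\}^E}\ \prod_vT_v\big(x|_{E(v)}\big).
\]
We use the scalar case of \cite[Appendix~D, Theorem~D.1]{Ope26}, which we quote in the form given in \cite[\S5.1]{Ye26}.

\begin{theorem}[OpenAI]
\label{thm:network}
Fix $C>0$. Consider a family of bipartite Boolean tensor networks over rings $\ZZ/2^{\nu}\ZZ$, each specified by a parameter $m\ge2$ and a description of length $m^{O(1)}$. Suppose that $\nu$, the graph, and any one entry of any $T_v$ can be computed from the description in time $m^{O(1)}$. Suppose also that $|E|\le Cm$, that $1\le\nu\le Cm$, and that all degrees are at most $\lceil m^{9/10}\rceil$. Then the value can be computed deterministically in time $2^{O(m/\sqrt{\log m})}$ and space $m^{O(1)}$.
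\end{theorem}

The large degrees allowed here make it possible to multiply integers with a linear number of edges. This is known \cite[\S5]{Ye26}, and we include the short proof. In the following lemma, each wire carries one bit from one gate to one other gate, and copying is done by gates.

\begin{lemma}
\label{lem:circuit}
Let $A\subset[0,2^h)^k$ be a region, where $h=O(m)$. Membership in $A$ can be decided from the $kh$ binary digits of a point by an acyclic circuit with $O(m)$ wires, in which each gate has $O(m^{3/4})$ inputs and outputs. The circuit can be constructed, and each gate evaluated, in time $m^{O(1)}$.
\end{lemma}

\begin{proof}
Write each inequality as $P_1\ge P_2$, where $P_1$ and $P_2$ have nonnegative coefficients. We then need a bounded number of copies, additions, comparisons and multiplications of nonnegative integers with at most $Cm$ bits, for some constant $C$. The first three operations have circuits with $O(m)$ wires and bounded gates.

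For multiplication we use one round of the Sch\"onhage--Strassen method~\cite{SS71}. Let $r$ be the least power of two with $r^4\ge2Cm$, and put $n=r^2$. Each operand has at most $n/2$ digits in base $2^n$. The product is $\sum_{i<n}c_i2^{ni}$, where $(c_i)$ is the cyclic convolution of length $n$ of the padded digit vectors, and $0\le c_i<2^{3n}$.

We compute this convolution in $\ZZ/(2^{3n}+1)\ZZ$. There $n$ is invertible, and $\omega=2^6$ satisfies $\omega^{n/2}=-1$. So three Fourier transforms of length $n$ and $n$ pointwise products suffice. A transform of length $r^2$ consists of two layers of $r$ transforms of length $r$, with multiplications by powers of $\omega$ in between. Make each short transform, with its multiplications, a single gate. Such a gate has $O(rn)=O(m^{3/4})$ wires, and each layer has $O(n^2)=O(m)$ wires. Finally, the terms $c_i2^{ni}$ with $i$ in one class modulo $3$ occupy disjoint bit positions, so two additions yield the product.
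\end{proof}

\subsection{Evaluation of generating functions}

\begin{theorem}
\label{thm:gf}
Let $A\subset\ZZ_{\ge0}^k$ be a region, and let $z_1,\ldots,z_k$ be cheap numbers of modulus at most $1$. Then the sum \eqref{eq:gf} can be approximated with negligible error in time $p\,2^{O(m/\sqrt{\log m})}$ and space $p\,m^{O(1)}$.
\end{theorem}

\begin{proof}
\emph{Rounding.} Choose $h=O(m)$ with $A\subset[0,2^h)^k$. Put $N=kh$, and identify $A$ with a subset of $\{0,1\}^N$ by binary expansion. The sum becomes $\sum_{x\in A}\prod_{t=1}^Nw_t^{x_t}$, where the $w_t$ are the numbers $z_i^{2^l}$ with $0\le l<h$. Repeated squaring gives Gaussian integers $W_t(1)$ such that $2^{-p}W_t(1)-w_t$ is negligible, because errors grow by a factor $2^{O(h)}=p^{O(1)}$. Put $W_t(0)=2^p$ and
\begin{equation}
Z=\sum_{x\in A}\prod_{t=1}^NW_t(x_t)\in\ZZ[i].
\label{eq:Z}
\end{equation}
Since $|w_t|\le1$ and $2^N=p^{O(1)}$, the number $2^{-pN}Z$ differs negligibly from \eqref{eq:gf}. We will compute $Z$ exactly. Note that $|Z|\le2^{(p+2)N}$.

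\emph{Removing $i$.} Let $B=2^{(p+2)N+2}$. Replace each weight $W$ in \eqref{eq:Z} by the integer $\Real(W)+B\Imag(W)$, and call the resulting sum $Z^*$. Then
\[
Z^*\equiv\Real(Z)+B\Imag(Z)\pmod{B^2+1}.
\]
This determines $Z$, since $|Z|\le B/4$. The new weights have $O(pm)$ bits, and $Z^*$ has $O(pm^2)$ bits.

\emph{First reduction.} By Chebyshev's estimate, $Z^*$ is determined by its residues modulo the primes $\ell$ up to a bound $O(pm^2)$. Listing these primes, reducing the $2N$ weights modulo all of them, and reconstructing $Z^*$ from its residues take time $p\,m^{O(1)}$ with remainder trees \cite[Chapter~10]{GG13}.

Fix $\ell$, replace the weights by their residues in $[0,\ell)$, and call the resulting integer sum $Z_\ell$. Then $Z_\ell\equiv Z^*\pmod\ell$ and $0\le Z_\ell\le(2\ell)^N=2^{O(m^2)}$.

\emph{Second reduction.} The integer $Z_\ell$ is in turn determined by its residues modulo the primes $\ell'$ up to a bound $O(m^2)$. Fix $\ell'$, and divide the $N$ bits into $O(m/\log m)$ blocks of at most $\lceil\log_2m\rceil$ bits. Define the weight of an assignment to a block as the product of the weights of its bits, reduced modulo $\ell'$ into $[0,\ell')$. Let $Z_{\ell,\ell'}$ be the sum over $x\in A$ of the product of the block weights. Then $Z_{\ell,\ell'}\equiv Z_\ell\pmod{\ell'}$ and
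\[
0\le Z_{\ell,\ell'}\le2^N(\ell')^{O(m/\log m)}=2^{O(m)}.
\]
It is therefore enough to find $Z_{\ell,\ell'}$ modulo $2^\nu$ for some $\nu=O(m)$.

\emph{Contraction.} Turn the circuit of Lemma~\ref{lem:circuit} into a network whose edges are the wires. Each gate becomes a vertex whose function is $1$ if the outputs are correct for the inputs, and $0$ otherwise. The output wire ends at a vertex whose function is the bit on that wire. The input wires of each block start at a vertex whose function is the block weight. Every input has exactly one consistent extension to all wires, so the value of the network is $Z_{\ell,\ell'}$. Subdividing each edge by a vertex that tests equality makes the graph bipartite and preserves the value.

This network has $O(m)$ edges and degrees $O(m^{3/4})$. It is described by the inequalities for $A$, the prime $\ell'$ and $2N$ residues, which occupy $m^{O(1)}$ bits. Theorem~\ref{thm:network} therefore applies. There are $O(pm^4)$ pairs $(\ell,\ell')$, and the workspace for the contractions can be reused. This gives both bounds.
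\end{proof}

\subsection{Short functions}

To apply Theorem~\ref{thm:gf} to nested sums, we allow the generating function to depend on integer parameters.

\begin{definition}
A function on a region $D\subset\ZZ^r$ is \emph{short} if, up to a uniformly negligible error, it is a sum of a bounded number of functions
\begin{equation}
x\longmapsto c\sum_{y\,:\,(x,y)\in A}z_1^{y_1}\cdots z_k^{y_k},
\label{eq:short}
\end{equation}
where $A\subset D\times\ZZ_{\ge0}^k$ is a region, the numbers $c,z_1,\ldots,z_k$ are cheap, and $|z_i|\le1$.
\end{definition}

The function and its domain may depend on $p$. When $r=0$, a short function is a single number, and Theorem~\ref{thm:gf} evaluates it.

\begin{lemma}
\label{lem:closure}
The following functions are short on any region:
\begin{itemize}
\item small polynomials;
\item $z^{P(x)}$, for a small polynomial $P\ge0$ and a cheap $z$ with $|z|\le1$;
\item fixed functions with algebraic values that are periodic in each variable.
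\end{itemize}
Shortness is preserved by addition, multiplication, cheap scalar factors, restriction to a subregion, extension by zero to a larger region, substitution of small polynomials, and summation over some of the variables.
\end{lemma}

\begin{proof}
Short functions have modulus $p^{O(1)}$, and regions have $p^{O(1)}$ points. Each operation therefore keeps errors negligible, and we need only consider functions of the form \eqref{eq:short}.

For a product, use disjoint sets of variables $y$ and impose both sets of conditions. Restriction and substitution only change the inequalities. To sum over a variable $x_i\in[-H,H]$, add $x_i+H$ to the list of variables $y$, with base $z=1$. The other operations are immediate.

A small polynomial $P(x)$ is the number of $y$ with $0\le y<P(x)$ minus the number with $0\le y<-P(x)$. For $z^{P(x)}$, impose $y=P(x)$. The indicator function of $x_i\equiv r\pmod q$ counts the solutions $u$ of $x_i=r+qu$, and periodic functions are linear combinations of products of such indicators.
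\end{proof}

\subsection{Powers and logarithms}
\label{sect:powers}

We recall the error bound for the trapezoidal rule \cite[Theorem~5.1]{TW14}. Let $g$ be analytic in the strip $|\Imag(t)|<\delta$ and tend uniformly to zero at infinity there. If $\int_\RR|g(u+iv)|\,du\le C$ for all $|v|<\delta$, then
\begin{equation}
\left|\frac1T\sum_{k\in\ZZ}g(k/T)-\int_\RR g(t)\,dt\right|\le\frac{2C}{e^{2\pi\delta T}-1}.
\label{eq:trap}
\end{equation}

\begin{lemma}
\label{lem:powers}
Let $\alpha$ and $\beta$ be cheap, with $\Real(\alpha)\ge1/2$ and $\Real(\beta)\ge0$. Fix $r\in\QQ$. Then the principal values of $(\alpha+\beta x)^r$ and $\log(\alpha+\beta x)$ are short functions on $0\le x\le H$, for any $H=p^{O(1)}$.
\end{lemma}

\begin{proof}
Choose an integer $\Lambda=p^{O(1)}$ so that $1$ and all the values $\alpha+\beta x$ lie in the convex set
\[
\Omega=\{\lambda\in\CC:\ \Real(\lambda)\ge1/2,\ |\lambda|\le\Lambda\}.
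\]
Fix an even integer $b\ge2$, and put $\delta=1/(b\Lambda)$ and $T=b\Lambda p$. For $\lambda\in\Omega$, the integral of $g(t)=\exp(-\lambda t^b)$ over $\RR$ is $2\Gamma(1+1/b)\lambda^{-1/b}$. If $t=u+iv$ with $|v|\le\delta$, then $|t^b-u^b|\le b\delta(|u|+1)^{b-1}$, and so
\[
\Real(\lambda t^b)\ge u^b/2-(|u|+1)^{b-1}.
\]
Hence \eqref{eq:trap} applies with $\delta T=p$ and with $C$ depending only on $b$. The terms with $|k|>2pT$ contribute at most $2\int_{2p}^\infty e^{-u/2}du=4e^{-p}$. We conclude that, uniformly on $\Omega$,
\begin{equation}
2\Gamma(1+1/b)\,\lambda^{-1/b}=\frac1T\sum_{|k|\le2pT}\exp(-\lambda k^b/T^b)+O(e^{-p}).
\label{eq:root}
\end{equation}

For $\lambda=\alpha+\beta x$, the summand is $z_1^{k^b}z_2^{xk^b}$, where $z_1=e^{-\alpha/T^b}$ and $z_2=e^{-\beta/T^b}$ are cheap and have modulus at most $1$. So $\lambda^{-1/b}$ is short by Lemma~\ref{lem:closure}, and so is $\lambda$ itself. Take $b$ with $br\in\ZZ$ and an integer $n\ge\max(r,0)$. Then $\lambda^r=\lambda^n(\lambda^{-1/b})^{b(n-r)}$ is a product of a bounded number of short functions.

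For the logarithm, take $b=2$ and square \eqref{eq:root}. With $k=(k_1,k_2)$ running over $|k_1|,|k_2|\le2pT$, and $Q(k)=k_1^2+k_2^2$, we get
\[
\frac\pi\lambda=\frac1{T^2}\sum_ke^{-\lambda Q(k)/T^2}+O(e^{-p})
\]
uniformly on $\Omega$. Integration along the segment from $1$ to $\lambda$ gives
\begin{equation}
\pi\log\lambda=\frac{\lambda-1}{T^2}+\sum_{k\ne0}\frac{e^{-Q(k)/T^2}-e^{-\lambda Q(k)/T^2}}{Q(k)}+O(\Lambda e^{-p}).
\label{eq:log}
\end{equation}
The factor $1/Q(k)$ is obtained by substituting $Q(k)-1$ in the function $(1+x)^{-1}$, which we have just shown to be short. The right side is therefore short when $\lambda=\alpha+\beta x$.
\end{proof}

\subsection{Overall algorithm}
\label{sect:overall}

We can now complete the proof of Theorem~\ref{thm:main}. Let $I_j$ be the $j$th derivative of the entire function $(u-1)\zeta(u,a)$ at $u=s$. Each Laurent coefficient of $\zeta(u,a)$ at $s$ is a fixed rational combination of finitely many $I_j$. By \eqref{eq:integral}, we have $I_j=\int_\RR g(x)\,dx$, where
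\[
g(x)=\frac\pi2\,\lambda^{1-s}(-\log\lambda)^j\sech^2(\pi x),\qquad\lambda=a-\tfrac12+ix .
\]
For $x=u+iv$ with $|v|\le1/4$, we have $\Real(\lambda)\ge1/4$ and
\[
|\cosh(\pi x)|^2=\sinh^2(\pi u)+\cos^2(\pi v)\ge\tfrac14e^{2\pi|u|}.
\]
Thus $|g(x)|\le p^{O(1)}(1+|u|)^{O(1)}e^{-2\pi|u|}$ in this strip. Applying \eqref{eq:trap} with $T=p$ and truncating, we find that $I_j$ differs negligibly from
\begin{equation}
\frac1p\sum_{|k|\le p^2}g(k/p).
\label{eq:outer}
\end{equation}

It remains to see that $k\mapsto g(k/p)$ is short. On each of the ranges $k\ge0$ and $k<0$, we have $\lambda=\alpha+\beta|k|$ with $\alpha=a-1/2$ and $\beta=\pm i/p$. So Lemma~\ref{lem:powers} applies to $\lambda^{1-s}$ and $\log\lambda$. The last factor of $g$ equals $1$ at $k=0$. For $k\ne0$ it is
\begin{equation}
\sech^2(\pi k/p)=4\sum_{n\ge1}(-1)^{n-1}n\,\big(e^{-2\pi/p}\big)^{n|k|},
\label{eq:sech}
\end{equation}
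where the terms with $n>p^2$ have a negligible sum. By Lemma~\ref{lem:closure}, the number \eqref{eq:outer} is short. This proves Theorem~\ref{thm:main}, and the resulting procedure is as follows.

\begin{algorithm}[Evaluation of $I_j$ with negligible error]\leavevmode
\begin{itemize}
\item Substitute \eqref{eq:root}, \eqref{eq:log} and the truncation of \eqref{eq:sech} into \eqref{eq:outer}. Use Lemma~\ref{lem:closure} to write the result as a bounded linear combination of sums \eqref{eq:gf}.
\item For each of these sums:
\begin{itemize}
\item Round the powers $z_i^{2^l}$ to $p$ bits, form the integer weights of $Z^*$, and reduce them modulo all primes $\ell$ up to $O(pm^2)$.
\item For each $\ell$ and each prime $\ell'$ up to $O(m^2)$, compute $Z_{\ell,\ell'}$ by Theorem~\ref{thm:network}.
\item Recover the integers $Z_\ell$, then $Z^*$, and then $2^{-pN}Z$.
\end{itemize}
\item Form the linear combination of the results.
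\end{itemize}
\end{algorithm}

We have not implemented this algorithm, and we do not expect it to compete with the approximate functional equation at any feasible precision.

\section{General Dirichlet series}
\label{sect:series}

A fixed sequence $(a_n)_{n\ge1}$ will be called \emph{short} if its restriction to $1\le n\le p^c$ is short for every fixed positive integer $c$. Such a sequence grows at most polynomially.

Several functions below satisfy a bound
\begin{equation}
|f(w)|\le(2+|w|)^{C(1+|\Real w|)}
\label{eq:growth}
\end{equation}
with a constant $C$. Among entire functions, this property is preserved by products, translations and real dilations. By Cauchy's estimate it is also preserved by differentiation.

The bound holds for $(w-\kappa)L(w)$ whenever $L$ is one of the functions in Theorem~\ref{thm:higher}(a)--(c) and $\kappa$ is its pole. (If there is no pole, take $\kappa=1$.) Indeed, $L$ is bounded in a right half-plane. In a left half-plane, \eqref{eq:growth} follows from the functional equation, the reflection formula for $\Gamma$ and Stirling's formula. In the remaining strip it follows from the Phragm\'en--Lindel\"of principle. In particular, \eqref{eq:growth} holds for the entire function
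\[
\eta(w)=(1-2^{1-w})\zeta(w),
\]
whose Dirichlet series is $\sum_{k\ge1}(-1)^{k-1}k^{-w}$.

\subsection{Smoothing}
\label{sect:smoothing}

We need a cutoff that is short and that reproduces the value of a Dirichlet series with exponentially small error. The weight $e^{-n/X}$ is short, but the poles of its Mellin transform leave errors of size $X^{-1},X^{-2},\ldots$. We cancel these poles, together with any poles of the series itself, against the trivial zeros of $\eta$.

\begin{lemma}
\label{lem:smoothing}
Fix integers $b,\mu\ge1$ and a short sequence $(a_n)$. Suppose that $D(w)=\sum a_nn^{-w}$ extends meromorphically to $\CC$, and that its poles lie in $\{-1/b,-2/b,\ldots\}$ and have order less than $\mu$. Suppose also that $D$ satisfies \eqref{eq:growth} at all points whose distance from $\frac1b\ZZ$ is at least $1/(2b)$. Then $D(0)$ is computable in almost linear time.
\end{lemma}

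\begin{proof}
Put $\phi(w)=\Gamma(w)\,(2\eta(2bw))^\mu$. For $X>0$ and a large fixed $c$, termwise Mellin inversion gives
\begin{equation}
\begin{aligned}
S&:=2^\mu\sum_{n,k_1,\ldots,k_\mu\ge1}(-1)^{k_1+\cdots+k_\mu-\mu}\,a_n\exp\!\left(-\frac{n(k_1\cdots k_\mu)^{2b}}X\right)\\
&\phantom{:}=\frac1{2\pi i}\int_{\Real w=c}D(w)\phi(w)X^w\,dw .
\end{aligned}
\label{eq:smoothed}
\end{equation}
Since $\eta$ vanishes at $-2,-4,\ldots$, the factor $\eta(2bw)^\mu$ has a zero of order at least $\mu$ at each of $-1/b,-2/b,\ldots$. At these points $D(w)\Gamma(w)$ has poles of order at most $\mu$. The only possible pole of the integrand is therefore $w=0$. Its residue is $D(0)$, because $\eta(0)=1/2$.

The integrand decays exponentially in vertical strips, so we may move the contour to the line $w=-p-1/(2b)+it$. On this line, the recurrence for $\Gamma$ gives $\Gamma(w)=O(e^{-|t|})$ uniformly in $p$. By \eqref{eq:growth}, there are integer constants $C_1$ and $C_2$ such that, for $X\ge1$,
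\[
|S-D(0)|\le X^{-p}\int_\RR(p+3+|t|)^{C_1p}e^{-|t|}\,dt\le X^{-p}p^{C_2p}.
\]
We take $X=p^{C_2+1}$, which makes this error negligible.

The terms of \eqref{eq:smoothed} with $n(k_1\cdots k_\mu)^{2b}=y$ have total modulus $O(y^{C_3}e^{-y/X})$ for a constant $C_3$. Those with $y>pX$ therefore have a negligible sum. What remains is short by Lemma~\ref{lem:closure}, and Theorem~\ref{thm:gf} evaluates it.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:higher}}
\label{sect:higher}

Let $L(u)=\sum c_nn^{-u}$ be as in (a), (b) or (c), and suppose for the moment that $(c_n)$ is short. With $\kappa\in\QQ$ as above, the function $L^*(u)=(1-2^{\kappa-u})L(u)$ is entire and satisfies \eqref{eq:growth}. Its coefficients are $c_n^*=c_n-2^\kappa c_{n/2}$, where $c_{n/2}=0$ for odd $n$, and they form a short sequence.

For rational $s$, the sequence $a_n=c_n^*\,n^{-s}(-\log n)^j$ is short by Lemma~\ref{lem:powers}. Its Dirichlet series is $D(w)=(L^*)^{(j)}(s+w)$. Lemma~\ref{lem:smoothing}, with $b=\mu=1$, thus gives every Taylor coefficient of $L^*$ at $s$. Dividing by the expansion of $1-2^{\kappa-u}$ gives the Laurent coefficients of $L$. It remains to check that $(c_n)$ is short, and then to treat (d).

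\subsubsection{Quadratic forms}

For a form $Q$, the coefficient $c_n$ counts the integer solutions of $Q(x)=n$. Their coordinates are $O(\sqrt n)$, so this is a short function by definition.

\subsubsection{Number fields}

Let $K$ be the field, $d$ its degree, and $\mathfrak f$ the modulus of the character. The coefficient $c_n$ is a fixed linear combination of the numbers of integral ideals of norm $n$ in the narrow ray classes modulo $\mathfrak f$. Fix such a class and an integral ideal $\mathfrak b$ in it. The integral ideals of the class are the ideals $\alpha\mathfrak b$, where $\alpha\in1+\mathfrak f\mathfrak b^{-1}$ is nonzero and totally positive. The element $\alpha$ is unique up to the group $U$ of totally positive units congruent to $1$ modulo $\mathfrak f$ \cite[Chapter~VII, \S9]{Neu99}.

By Dirichlet's unit theorem, there is an integer $c$ such that every $U$-orbit contains an element satisfying
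\begin{equation}
|\sigma\alpha|^d\le c\,N\alpha\qquad\text{for all embeddings }\sigma:K\to\CC .
\label{eq:balanced}
\end{equation}
These inequalities imply $|\sigma\alpha|^d\ge c^{1-d}N\alpha$. So if both $\alpha$ and $\varepsilon\alpha$ satisfy them, where $\varepsilon\in U$, then all conjugates of $\varepsilon$ have modulus at most $c$. This confines $\varepsilon$ to a fixed finite set.

Let $x\in\ZZ^d$ be the coordinates of $\alpha-1$ in a basis of $\mathfrak f\mathfrak b^{-1}$. From each orbit, select the element that satisfies \eqref{eq:balanced} and has lexicographically least $x$. By the finiteness just noted, the selected points are described by a fixed semialgebraic condition with real algebraic coefficients. By the Tarski--Seidenberg theorem, this condition is a Boolean combination of polynomial inequalities with integer coefficients. The equation $N\mathfrak b\,N\alpha=n$ is also polynomial, and \eqref{eq:balanced} gives $x=O(n^{1/d})$. The number of ideals of norm $n$ in the class is therefore short.

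\subsubsection{Modular forms}

Regard the newform $f$ as a form on $\Gamma(N)$ for some $N\ge3$. Khuri-Makdisi~\cite{KM12} proved that every modular form of weight at least $2$ on $\Gamma(N)$ is a polynomial in the Eisenstein series of weight $1$ on $\Gamma(N)$. The space of these Eisenstein series is spanned by functions
\[
e_0+\sum_{u,v\ge1}\psi(u,v)\,e^{2\pi iuv\tau/N},
\]
where $e_0$ and the values of $\psi$ are algebraic, and $\psi$ is periodic in both variables \cite[\S4.8]{DS05}. The Fourier coefficients of $f$ are algebraic, so by linear algebra the polynomial can be taken to have algebraic coefficients. Thus $c_n$ is a fixed linear combination of sums of periodic functions over the positive solutions of equations $u_1v_1+\cdots+u_lv_l=Nn$. It is short by Lemma~\ref{lem:closure}.

\subsubsection{Artin $L$-functions}

By Brauer's theorem, an Artin $L$-function is a quotient of products of functions of type (b). The orders of the factors at $s$ are fixed integers, which we build into the algorithm. The required coefficient is then obtained from finitely many coefficients of the factors by a bounded number of arithmetic operations, in which every divisor is a nonzero constant. This completes the proof. \qed

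\subsection{Proof of Theorem~\ref{thm:sums}}
\label{sect:sums}

Any fixed number of terms can be computed directly, so we may assume that $n_0\ge2+2\max|\alpha|$. Put $a_n=F(n)$ for $n\ge n_0$ and $a_n=0$ otherwise. This sequence is short by Lemmas~\ref{lem:closure} and~\ref{lem:powers}.

Expand $(1+\alpha/n)^r$ and $\log(1+\alpha/n)$ in powers of $1/n$. For suitable integers $b,\mu\ge1$, this gives
\[
F(n)=\sum_{l}\,\sum_{0\le k<\mu}c_{l,k}\,n^{-l/b}(-\log n)^k,\qquad c_{l,k}=O\big((n_0/2)^{l/b}\big),
\]
where the integer $l$ is bounded below. Since $\sum F(n)$ converges absolutely, inspection of the dominant term shows that only indices $l>b$ occur. Hence
\[
D(w)=\sum_{n\ge n_0}F(n)n^{-w}=\sum_{l>b}\,\sum_{0\le k<\mu}c_{l,k}\,\zeta^{(k)}(w+l/b,n_0).
\]

The terms with $\Real(w)+l/b\ge3$ are $O(n_0^{-\Real w}2^{-l/b})$. So the series continues $D$ meromorphically, with poles of order at most $\mu$ at the negative numbers $1-l/b$. There are $O(1+|\Real w|)$ other terms, and their coefficients have size $2^{O(1+|\Real w|)}$. When $w$ is at distance at least $1/(2b)$ from $\frac1b\ZZ$, each of their zeta factors satisfies \eqref{eq:growth} with a common constant. This follows from the bound for $(w-1)\zeta(w)$ and Cauchy's estimate. Thus $D$ satisfies \eqref{eq:growth} at these points, and Lemma~\ref{lem:smoothing} applies with $\mu+1$ in place of $\mu$. \qed

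\section{Evaluation for irrational $s$}
\label{sect:irrational}

The rationality of $s$ is needed only for Lemma~\ref{lem:powers}. Formula \eqref{eq:root} produces a $b$th root from exponents $k^b$, and these must have $O(\log p)$ bits. We do not know whether $n\mapsto n^{-s}$ is short for $s=\sqrt2$, or for a general complex $s$. If it were, \S\ref{sect:higher} would apply at that point as well. The question in~\cite{Joh21a} is therefore answered here for rational $s$, but not for irrational algebraic $s$.

For a similar reason, our bounds are not uniform in the height of $s$, since a large integer exponent requires a long product of short functions. In particular, we do not improve on Harvey's $n^{4/3+o(1)}$ bound for the $n$th Bernoulli number~\cite{Har14}.

Finally, our reductions use $p(\log p)^{O(1)}$ bit operations and $p(\log p)^{O(1)}$ calls to Theorem~\ref{thm:network}, so any faster contraction algorithm improves all the results at once. It would be interesting to know whether $\zeta(1/2)$ can be computed in time $p(\log p)^{O(1)}$, and whether the exponent $1$ can be reached by a method that is useful in practice.

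\begin{thebibliography}{GHH$^+$23}

\bibitem[BB88]{BB88}
J.~M. Borwein and P.~B. Borwein.
On the complexity of familiar functions and numbers.
\emph{SIAM Review}, 30:589--601, 1988.

\bibitem[Bor87]{Bor87}
P.~B. Borwein.
Reduced complexity evaluation of hypergeometric functions.
\emph{Journal of Approximation Theory}, 50:193--199, 1987.

\bibitem[Bre76]{Bre76}
R.~P. Brent.
Fast multiple-precision evaluation of elementary functions.
\emph{Journal of the ACM}, 23:242--251, 1976.

\bibitem[DS05]{DS05}
F.~Diamond and J.~Shurman.
\emph{A First Course in Modular Forms}.
Springer, 2005.

\bibitem[GG13]{GG13}
J.~von~zur Gathen and J.~Gerhard.
\emph{Modern Computer Algebra}.
Cambridge University Press, third edition, 2013.

\bibitem[GHH$^+$23]{GHHKS23}
S.~Ghosh, P.~Harsha, S.~Herdade, M.~Kumar, and R.~Saptharishi.
Fast numerical multivariate multipoint evaluation.
arXiv:2304.01191, 2023.

\bibitem[Har14]{Har14}
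D.~Harvey.
A subquadratic algorithm for computing the $n$-th Bernoulli number.
\emph{Mathematics of Computation}, 83:2471--2477, 2014.

\bibitem[JB19]{JB19}
F.~Johansson and I.~V. Blagouchine.
Computing Stieltjes constants using complex integration.
\emph{Mathematics of Computation}, 88:1829--1850, 2019.

\bibitem[Joh21a]{Joh21a}
F.~Johansson.
Rapid computation of special values of Dirichlet $L$-functions.
arXiv:2110.10583, 2021.

\bibitem[Joh21b]{Joh21b}
F.~Johansson.
Arbitrary-precision computation of the gamma function.
arXiv:2109.08392, 2021.

\bibitem[Joh26]{Joh26}
F.~Johansson.
Computing infinite sums of holonomic functions.
arXiv:2611.38074, 2026.

\bibitem[KM12]{KM12}
K.~Khuri-Makdisi.
Moduli interpretation of Eisenstein series.
\emph{International Journal of Number Theory}, 8:715--748, 2012.

\bibitem[KU11]{KU11}
K.~S. Kedlaya and C.~Umans.
Fast polynomial factorization and modular composition.
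\emph{SIAM Journal on Computing}, 40:1767--1802, 2011.

\bibitem[Neu99]{Neu99}
J.~Neukirch.
\emph{Algebraic Number Theory}.
Springer, 1999.

\bibitem[Ope26]{Ope26}
OpenAI.
The Exponential Time Hypothesis is False.
OpenAI Math Release preprint, October 25, 2026. \url{https://github.com/openai/math}.

\bibitem[SS71]{SS71}
A.~Sch\"onhage and V.~Strassen.
Schnelle Multiplikation gro{\ss}er Zahlen.
\emph{Computing}, 7:281--292, 1971.

\bibitem[TW14]{TW14}
L.~N. Trefethen and J.~A.~C. Weideman.
The exponentially convergent trapezoidal rule.
\emph{SIAM Review}, 56:385--458, 2014.

\bibitem[Ye26]{Ye26}
X.~Ye.
Computing Dirichlet's primes: from Dirichlet's GRH to $N^{o(1)}$.
arXiv:2612.17764, 2026.

\end{thebibliography}

\end{document}
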